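\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Str}{\mathcal{O}}
\newcommand{\Weyl}{\mathbb{A}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\quo}{/\!/}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\title{Simplicity of quantizations of Hamiltonian reductions}
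\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Losev conjectured that every quantization of a $\Q$-factorial terminalization of a conical symplectic singularity is a simple sheaf of algebras, and proved this for quotients of a symplectic vector space by a finite group. We prove the conjecture for Hamiltonian reductions by an arbitrary reductive group, subject to one inequality on the weights that is vacuous for finite groups. This covers all quiver varieties and almost all representations of a given semisimple group. The main step is to show that a quantum Hamiltonian reduction is simple when its parameter lies in an explicit region. As an application, we prove the Levasseur--Stafford conjecture on differential operators on rings of invariants for almost all representations of a semisimple group.
\end{abstract}
\maketitle

\section{Introduction}
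This paper extends the simplicity theorem of Losev, \cite[Theorem 1.1]{L1}, from finite groups to reductive groups, and applies the result to rings of differential operators.

We first recall the setting. Let $Y$ be a conical symplectic singularity over $\C$ and $X$ a $\Q$-factorial terminalization of $Y$. Each $\lambda\in\h:=H^2(X^{reg},\C)$ determines a filtered quantization $\D_\lambda$ of $\Str_X$. Losev conjectured that the sheaf of algebras $\D_\lambda$ is always simple, \cite[Conjecture 3.1]{L1}. This is easy when $X$ is smooth. He proved it for $Y=V/\Gamma$, where $\Gamma\subset\operatorname{Sp}(V)$ is finite, by means of symplectic reflection algebras.

Now let $G$ be a reductive group, not necessarily connected, acting linearly on a symplectic vector space $V$. Let $\mu:V\to\g^*$ be the quadratic moment map, and set $Y(G,V):=\mu^{-1}(0)\quo G$, where the fiber is taken as a scheme. Choose a maximal torus $T\subset G$ and let $\tf_\R$ be the real span of its cocharacters. For a $T$-module $E$ and $\xi\in\tf_\R$, let $p_E(\xi)$ be the sum of the positive eigenvalues of $\xi$ on $E$, counted with multiplicity. Put
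$$\Delta(\xi):=\tfrac12p_V(\xi)-p_\g(\xi).$$
We call the pair $(G,V)$ {\it positive} if $\Delta(\xi)>0$ for all nonzero $\xi\in\tf_\R$. These are the ``good or ugly'' theories of Gaiotto and Witten, \cite{GW}. Our main result is as follows.

\begin{Thm}\label{Thm:main}
Let $(G,V)$ be a positive pair. Then $Y=Y(G,V)$ is a conical symplectic singularity of dimension $\dim V-2\dim G$. For every $\Q$-factorial terminalization $X$ of $Y$ and every $\lambda\in H^2(X^{reg},\C)$, the sheaf of algebras $\D_\lambda$ is simple.
\end{Thm}

If $G$ is finite, then $\tf_\R=0$ and we recover \cite[Theorem 1.1]{L1}. In Section \ref{SS_examples} we check that the theorem applies to every conical affine quiver variety, including those with no symplectic resolution. For a connected semisimple $G$, it applies to all but finitely many $V$ in which no simple factor of $G$ fixes a nonzero vector.

We deduce Theorem \ref{Thm:main} from a statement about the quantum Hamiltonian reductions $\A(\chi)$ of the Weyl algebra of $V$. Here $\chi\in(\g^*)^G$, and the definition is recalled in Section \ref{SS_reduction}.

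\begin{Thm}\label{Thm:reduction}
For an arbitrary pair $(G,V)$ the following hold.
\begin{enumerate}
\item There is a finite set $\Xi$ of nonzero cocharacters of $T$, described in Section \ref{SS_toroidal}, with the following property. If $\Delta(\xi)+\chi(\xi)\notin\Z_{\leqslant0}$ for all $\xi\in\Xi$, then $\A(\chi)$ is a finite (possibly empty) product of simple algebras.
\item If $\Delta(\xi)+\operatorname{Re}\chi(\xi)>0$ for all nonzero $\xi\in\tf_\R$, then $\A(\chi)$ is simple and $\gr\A(\chi)=\C[Y(G,V)]$.
\end{enumerate}
\end{Thm}

To prove (1), we realize the regular $\A(\chi)$-bimodule inside the top de Rham cohomology of a simple holonomic $D$-module on $G$. The condition on $\Delta+\chi$ guarantees that the element $1$ comes from the minimal extension of this $D$-module to a compactification of $G$. Semisimplicity then follows from Mochizuki's decomposition theorem, \cite{Mo}. This argument was suggested by the convergence of the group averages used by Li, \cite{Li}, in the theta correspondence and by Gaiotto, \cite{Ga}, in the construction of sphere traces.

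Levasseur and Stafford, \cite{LS}, conjectured that the algebra $D(U\quo G)$ of differential operators on $\C[U]^G$ is simple for every finite dimensional $G$-module $U$. Known cases include finite groups, tori \cite{MV}, the classical rings of invariants \cite{LS}, and certain $\operatorname{SL}_2$-modules \cite{V2}. Theorem \ref{Thm:reduction} gives the following.

\begin{Thm}\label{Thm:LS}
If $p_U(\xi)>p_\g(\xi)$ for all nonzero $\xi\in\tf_\R$, then $D(U\quo G)$ is simple. For a connected semisimple $G$, the inequality holds for $U=\g^{\oplus m}$ with $m\geqslant2$, and for all but finitely many $U$ in which no simple factor of $G$ fixes a nonzero vector.
\end{Thm}

Let us compare these results with earlier work. Losev, Mason-Brown and Matvieievskyi conjectured that the canonical quantization of $\C[Y]$ is simple, \cite[Section 5.5]{LMM}. For covers of nilpotent orbits this is established in \cite{LMM,MM}. Theorem \ref{Thm:reduction} proves it for positive pairs with $Y$ $\Q$-factorial and terminal, where the quantization is unique. By \cite{FL}, most reductions of $U\oplus U^*$ by a semisimple group are of this kind. Simplicity of quantum Hamiltonian reductions was studied for tori in \cite{MV} and for polar representations in \cite{BLNS}. Tikaradze, \cite{Ti}, proved it for very generic $\chi$ when $\mu$ is flat and $G$ acts freely on $\mu^{-1}(\chi)$. We need neither freeness nor the existence of nonzero characters. That $Y$ has symplectic singularities was known for quiver varieties, \cite{BS}, and for $V=U\oplus U^*$ with $U$ $2$-large, \cite{HSS,FL}. See also \cite{HKLS} for examples with $G=\operatorname{SL}_2$.

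We do not settle Losev's conjecture for an arbitrary $Y$, nor the Levasseur--Stafford conjecture for an arbitrary $U$.

\section{Preliminaries}
\subsection{Hamiltonian reductions}\label{SS_reduction}
Set $d:=\dim V$. Let $\Weyl$ be the Weyl algebra generated by $V^*$, filtered so that $\gr\Weyl=\C[V]$. Symmetrizing the components of $\mu$ gives a $G$-equivariant Lie algebra map $\Phi:\g\to\Weyl$ with $[\Phi(x),a]=x.a$. Suppose that $x_i,y_i$ is a Darboux basis of $V^*$, with $[y_i,x_j]=\delta_{ij}$, and that $x_i,y_i$ have $T$-weights $w_i,-w_i$. Then
\begin{equation}\label{eq:comoment}
\Phi(\xi)=\sum_iw_i(\xi)\left(x_iy_i+\tfrac12\right),\qquad \xi\in\tf.
\end{equation}
For $\chi\in(\g^*)^G$ we set $\Phi_\chi:=\Phi+\chi$ and
$$\A(\chi):=\left(\Weyl/\Weyl\Phi_\chi(\g)\right)^G=\Weyl^G/\left(\Weyl\Phi_\chi(\g)\right)^G.$$

\subsection{Quantizations of $\Q$-factorial terminalizations}\label{SS_quant}
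Here $Y$ is any conical symplectic singularity. The algebras $\A_\lambda:=\Gamma(\D_\lambda)$ are filtered quantizations of $\C[Y]$. They are the specializations of a filtered algebra $\A_\h$ that is free over its central subalgebra $\C[\h]$. The algebra $\gr\A_\h$ is a flat graded Poisson deformation of $\C[Y]$, with $\h^*$ in positive degree. See \cite[Section 3]{BPW} and \cite[Section 2.3]{L1}. We use two results of Losev. A parameter is {\it Weil generic} if it lies outside a suitable countable union of proper closed subvarieties.

\begin{Prop}\label{Prop:Losev}\leavevmode
\begin{enumerate}
\item Every filtered quantization of $\C[Y]$ is isomorphic to some $\A_\lambda$, \cite[Theorem 3.4]{L2}.
\item If $\A_\lambda$ is simple for Weil generic $\lambda$, then $\D_\lambda$ is simple for all $\lambda\in\h$, \cite[Corollary 3.4, Proposition 3.9]{L1}.
\end{enumerate}
\end{Prop}

\subsection{Toroidal compactifications}\label{SS_toroidal}
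Choose a smooth projective fan in $\tf_\R$ that is stable under the Weyl group of $G^\circ$, and such that no root and no weight of $V$ changes sign on any cone. We let $\Xi$ be the set of primitive generators of its rays.

Suppose that $G$ is connected. The fan defines a smooth projective $G\times G$-equivariant compactification $j:G\hookrightarrow\overline G$ with the following local structure, see \cite[Section 6.2]{BK}. Take a maximal cone, with generators $\xi_1,\dots,\xi_r\in\Xi$, and set $t(z):=\prod_k\xi_k(z_k)$. Let $N_+$ and $N_-$ be the maximal unipotent subgroups whose roots are, respectively, nonnegative and nonpositive on this cone. For $g_1,g_2\in G$, the map $(u,z,u')\mapsto u\,t(z)\,u'$ extends to an open embedding
\begin{equation}\label{eq:chart}
g_1N_+\times\C^r\times N_-g_2\hookrightarrow\overline G.
\end{equation}
The preimage of $G$ is given by $z_1\cdots z_r\neq0$, and these charts cover $\overline G$. Let $dg$ be a nonzero bi-invariant top form on $G$. The usual formula for $dg$ on the big cell reads, up to a scalar,
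\begin{equation}\label{eq:Haar}
dg=\prod_kz_k^{-p_\g(\xi_k)-1}\;du\wedge dz_1\wedge\dots\wedge dz_r\wedge du'.
\end{equation}

\subsection{Semisimple holonomic $D$-modules}\label{SS_Dmod}
Fix an isomorphism of $\Weyl^e:=\Weyl\otimes\Weyl^{opp}$ with the algebra of differential operators on $\C^d$. For a smooth variety $Z$, we identify quasi-coherent $D_Z\otimes\Weyl^e$-modules with $D$-modules on $Z\times\C^d$. For such a module $\M$, set
$$\mathsf H(Z,\M):=\mathbb H^{\dim Z}(Z,\Omega_Z^\bullet\otimes\M).$$
This $\Weyl$-bimodule is the zeroth cohomology of the direct image of $\M$ to $\C^d$. A global section of $\omega_Z\otimes\M$ has a class in $\mathsf H(Z,\M)$, and taking classes commutes with restriction to open subsets of $Z$.

The following is a special case of Kashiwara's conjecture, proved by Mochizuki. It requires no regularity assumption.

\begin{Thm}[{\cite[Section 19.4]{Mo}}]\label{Thm:Mochizuki}
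If $Z$ is projective and $\M$ is semisimple and holonomic, then $\mathsf H(Z,\M)$ is a semisimple $\Weyl^e$-module.
\end{Thm}

\section{Singularities of $Y(G,V)$}
\subsection{Main result}
Let $K_\bullet$, with $K_k=(\Lambda^k\g\otimes\C[V])^G$, be the invariant part of the Koszul complex of $\mu$. We place $\g$ in degree $2$, so that $K_\bullet$ is a complex of graded modules over $S:=\C[V]^G$. Its zeroth homology is $\C[Y]$, where $Y=Y(G,V)$.

\begin{Prop}\label{Prop:geometry}
Let $(G,V)$ be positive. Then $H_k(K_\bullet)=0$ for $k>0$, and $Y$ is a normal variety of dimension $\dim V-2\dim G$ with symplectic singularities.
\end{Prop}

The grading on $\C[Y]$ is positive and the bracket has degree $-2$, so $Y$ is then a conical symplectic singularity.

\subsection{Modules of covariants}
In this subsection $(G,V)$ is positive and $G$ is connected. Set $s:=\dim V-\dim G$, and let $\m\subset S$ be the augmentation ideal.

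\begin{Lem}\label{Lem:stable}
There is a closed orbit in $V$ with finite stabilizer. In particular, $\dim S=s$.
\end{Lem}
\begin{proof}
Choose a closed orbit $Gv$ of maximal dimension, and set $L:=G_v^\circ$. Let $N$ be the sum of the nontrivial isotypic components of the $L$-module $V/\g v$. By Luna's slice theorem and the choice of $v$, the only closed $L$-orbit in $N$ is $\{0\}$. So $\C[N]^L=\C$.

Assume that $L\neq\{1\}$. On nonzero cocharacters of $L$ we have
\begin{equation}\label{eq:slice_ineq}
p_N=p_V-p_\g+p_\lf>p_\lf.
\end{equation}
In particular $N\neq0$. The $L$-modules $V,\g,\lf$ are self-dual, hence so is $N$. Since $N$ has no quadratic invariants, it is a sum of pairwise non-isomorphic irreducible symplectic modules.

Consider a summand with highest weight $\nu$. Its lowest weight is $-\nu$. If $2\nu$ is not a root, then the sum of a highest and a lowest weight vector of equal length has a closed orbit, by the Kempf--Ness criterion. Therefore $2\nu$ is a root. The only roots divisible by $2$ in the weight lattice are the long roots in type $C_l$, $l\geqslant1$. So the summands of $N$ are the tautological modules of distinct symplectic factors of $\lf$. For the coroot $\xi$ of $2\nu$ we get $p_N(\xi)=1$ and $p_\lf(\xi)\geqslant2$, which contradicts (\ref{eq:slice_ineq}).
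\end{proof}

\begin{Lem}\label{Lem:CM}
We have $H^i_\m(K_k)=0$ for $i\neq s$. The module $H^s_\m(K_k)$ is concentrated in degrees $\leqslant2k-d$.
\end{Lem}
\begin{proof}
Let $\gamma_1,\dots,\gamma_d$ be the weights of $V^*$. The zonotope $\sum_i[-1,0]\gamma_i$ has support function $p_V$. Every weight $\nu$ of $\Lambda\g\otimes\Lambda\g$ satisfies $\nu(\xi)\leqslant2p_\g(\xi)<p_V(\xi)$ for $\xi\neq0$, so it is an interior point of the zonotope. Hence
\begin{equation}\label{eq:critical}
\nu=-\sum_ia_i\gamma_i\quad\text{for some rational numbers }0<a_i<1.
\end{equation}

We apply a theorem of Van den Bergh, \cite[Theorem 1.3]{V1}, in the form given in \cite[Theorem 4.4.3]{SV}. Suppose that $V$ contains a closed orbit with finite stabilizer. Let $\tau$ be an irreducible $G$-module with highest weight $\eta$, and let $2\rho$ be the sum of the positive roots. The theorem says that $(\tau^*\otimes\C[V])^G$ is Cohen--Macaulay provided $\eta+2\rho\in\sum_i(-1,0]\gamma_i$. By Lemma \ref{Lem:stable} and (\ref{eq:critical}), this applies to all constituents of the self-dual module $\Lambda^k\g$. Since $K_k$ is torsion free over $S$, the first claim follows.

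It follows that the Hilbert series of $H^s_\m(K_k)$ is, up to sign, the expansion at $q=\infty$ of the Hilbert series of $K_k$. By the Weyl integration formula, the latter is $q^{2k}$ times a linear combination of the Hilbert series $P_\nu(q)$ of the weight spaces $\C[V]_\nu$, where $\nu$ runs over the weights of $\Lambda\g\otimes\Lambda\g$. So it remains to show that $P_\nu(q^{-1})\in q^d\Z[[q]]$.

This is an argument of Stanley. Let $C:=\{c\in\R^d_{\geqslant0}\mid\sum c_i\gamma_i=0\}$, let $C^\circ$ be its relative interior, and write $|c|=\sum c_i$. Take $a=(a_i)$ as in (\ref{eq:critical}). Adding $a$ to the exponent identifies the monomials of weight $\nu$ with the points of $C\cap(a+\Z^d)$. Apply the reciprocity theorem for rational cones, \cite{St}, to a lattice $\frac1e\Z^d$ containing $a$, and separate the cosets of $\Z^d$. This gives
$$q^{-|a|}P_\nu(q^{-1})=\pm\sum_{c\in C^\circ\cap(-a+\Z^d)}q^{|c|}.$$
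Every $c$ in this sum has $c_i\geqslant1-a_i$ for all $i$, so $|c|\geqslant d-|a|$, as needed.
\end{proof}

\subsection{Proof of Proposition \ref{Prop:geometry}}
\begin{proof}
We use induction on $\dim G$. The claim for $G^\circ$ implies the claim for $G$: taking $G/G^\circ$-invariants is exact, and a finite symplectic quotient of a variety with symplectic singularities has symplectic singularities, \cite[Proposition 2.4]{Be}. We can also split off the factor $V^G$. So assume that $G$ is connected and nontrivial and that $V^G=0$. Set $2n:=\dim V-2\dim G$.

{\it Step 1}. Let $y\in Y\setminus\{0\}$ correspond to a closed orbit $Gv\subset\mu^{-1}(0)$. Set $L:=G_v$ and $V':=(\g v)^\perp/\g v$. Then $L$ is reductive and $\dim L<\dim G$. As $L$-modules, $V\cong V'\oplus(\g/\lf)^{\oplus2}$. So $\dim V'-2\dim L=2n$, and the function $\Delta$ for $(L,V')$ is the restriction of the one for $(G,V)$. In particular, $(L,V')$ is positive.

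By the symplectic slice theorem, \cite{L3}, a saturated analytic neighborhood of $Gv$ is isomorphic, as a Hamiltonian $G$-manifold, to a neighborhood of the zero section in $G\times^L(\lf^\perp\oplus V')$. The invariant Koszul complex of this model is
$$\left(\Lambda^\bullet(\g/\lf)\otimes\C[\lf^\perp]\otimes\Lambda^\bullet\lf\otimes\C[V']\right)^L,$$
and the first two factors form a resolution of $\C$. So the completion of $H_k(K_\bullet)$ at $y$ is the completion at $0$ of the same homology for $(L,V')$. For $k=0$ this identification is Poisson.

By induction, $H_k(K_\bullet)$ is finite dimensional for $k>0$. Also $Y\setminus\{0\}$ is either empty or normal of pure dimension $2n$, with rational singularities and symplectic smooth locus. As $Y$ is a cone, $Y\setminus\{0\}$ is empty when $n\leqslant0$.

{\it Step 2}. Place $K_k$ in cohomological degree $-k$. By Lemma \ref{Lem:CM}, the local hypercohomology $\mathbb H^i_\m(K_\bullet)$ is a subquotient of $H^s_\m(K_{s-i})$. Since $s-\dim G=2s-d=2n$, we obtain:
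\begin{itemize}
\item[(a)] $\mathbb H^i_\m(K_\bullet)=0$ for $i<2n$;
\item[(b)] $\mathbb H^i_\m(K_\bullet)$ is concentrated in degrees $\leqslant2n-2i$.
\end{itemize}
By Step 1, $\mathbb H^i_\m(K_\bullet)$ equals $H_{-i}(K_\bullet)$ for $i<0$, and equals $H^i_\m(\C[Y])$ for $i\geqslant0$.

If $n\leqslant0$, then $\C[Y]=H^0_\m(\C[Y])$. This algebra contains $1$, so (b) forces $n=0$ and $\C[Y]=\C$. Thus $n\geqslant0$ in all cases, and (a) gives $H_k(K_\bullet)=0$ for $k>0$.

{\it Step 3}. Let $n>0$. By (a) and Step 1, $Y$ is Cohen--Macaulay of dimension $2n$. By Serre's criterion it is normal. By (b), $H^{2n}_\m(\C[Y])$ lives in negative degrees. A normal Cohen--Macaulay cone with this property that has rational singularities away from the vertex has rational singularities, \cite{Fl,Wa}.

The Poisson structure on $Y^{reg}$ is nondegenerate in codimension $1$, hence everywhere. So the canonical class is trivial and $Y$ is Gorenstein. Finally, a variety with rational Gorenstein singularities and symplectic smooth locus has symplectic singularities, \cite[Theorem 6]{Na}.
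\end{proof}

\begin{Cor}\label{Cor:gr}
If $(G,V)$ is positive, then $\gr\A(\chi)=\C[Y]$ for all $\chi$.
\end{Cor}
\begin{proof}
View $\Weyl$ as a right $\g$-module via $\Phi_\chi$. The invariant part $(\Weyl\otimes\Lambda^\bullet\g)^G$ of its Chevalley--Eilenberg complex is a filtered complex with zeroth homology $\A(\chi)$. Its associated graded is $K_\bullet$, which has no higher homology.
\end{proof}

\section{Simplicity of $\A(\chi)$}
In Sections \ref{SS_kernel} and \ref{SS_extension} the group $G$ is connected. We do not assume positivity.

\subsection{The module $\K$}\label{SS_kernel}
For $x\in\g$, let $x^R$ and $x^L$ be the right and left invariant vector fields on $G$ with value $x$ at $1$. For $b\in\Weyl$, we regard $g\mapsto g(b)$ as a section of $\Str_G\otimes\Weyl$. Let $\K$ be the free left $\Str_G\otimes\Weyl$-module on one generator $\kappa$. For a local section $F$ of $\Str_G\otimes\Weyl$, set
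\begin{equation}\label{eq:K}
(F\kappa)b:=F\,g(b)\,\kappa,\qquad x^R(F\kappa):=\left(x^R(F)+F\Phi_\chi(x)\right)\kappa.
\end{equation}
The second formula defines a flat connection because $[x^R,y^R]=-[x,y]^R$. The connection commutes with the left action of $\Weyl$. It commutes with the right action because $x^R(g(b))=[\Phi_\chi(x),g(b)]$. So $\K$ is a $D_G\otimes\Weyl^e$-module. At a point $g$ the field $x^L$ equals $(\Ad_gx)^R$, hence
\begin{equation}\label{eq:LR}
x^R\kappa=\Phi_\chi(x)\kappa,\qquad x^L\kappa=\kappa\,\Phi_\chi(x).
\end{equation}

\begin{Lem}\label{Lem:K}
The module $\K$ is simple and holonomic.
\end{Lem}
\begin{proof}
The sections $g(b)$ span $\Str_G\otimes\Weyl$ over $\Str_G$. So a submodule of $\K$ is a two-sided ideal of $\Str_G\otimes\Weyl$. Since $\Weyl$ is central simple, this ideal is $\mathcal I\otimes\Weyl$ for an ideal $\mathcal I\subset\Str_G$. By (\ref{eq:K}), $\mathcal I$ is stable under all vector fields, so it is $0$ or $\Str_G$.

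Filter $\C[G]$ by the powers of a finite dimensional $G\times G$-stable generating subspace containing $1$. The tensor product filtration on $\Gamma(\K)=\C[G]\otimes\Weyl$ has polynomial growth of degree $\dim G+d$. Each element of $D(G)\otimes\Weyl^e$ shifts it by a bounded amount. So the Gelfand--Kirillov dimension of $\Gamma(\K)$ is at most $\dim(G\times\C^d)$, and $\K$ is holonomic.
\end{proof}

Let $\beta\in\mathsf H(G,\K)$ be the class of $dg\otimes\kappa$, and set $B:=\Weyl\beta\Weyl$.

\begin{Lem}\label{Lem:invariants}
If $B$ is a semisimple $\Weyl$-bimodule, then $\A(\chi)$ is a finite product of simple algebras.
\end{Lem}
\begin{proof}
The fields $x^R,x^L$ preserve $dg$. So the forms $dg\otimes x^Rm$ and $dg\otimes x^Lm$ are exact for all $m\in\Gamma(\K)$. Since $G$ is affine and the fields $x^R$ trivialize its tangent bundle, we have $\mathsf H(G,\K)=\Gamma(\K)/\sum_xx^R\Gamma(\K)$. By (\ref{eq:K}) and (\ref{eq:LR}),
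\begin{equation}\label{eq:beta}
\Phi_\chi(\g)\beta=\beta\,\Phi_\chi(\g)=0,\qquad a\beta=\beta a\ \text{ for }a\in\Weyl^G.
\end{equation}
Suppose that $a\in\Weyl^G$ and $a\beta=0$. Then $a=\sum_i\left(e_i^R(F_i)+F_i\Phi_\chi(e_i)\right)$ for a basis $e_i$ of $\g$ and some $F_i\in\C[G]\otimes\Weyl$. Applying the Reynolds operator $\C[G]\to\C$, we get $a\in\Weyl\Phi_\chi(\g)$. So $a\mapsto a\beta$ identifies $\A(\chi)$ with $\Weyl^G\beta$ as an $\Weyl^G$-bimodule.

Let $(x,y)\in\g\oplus\g$ act on $B$ by $m\mapsto\Phi_\chi(x)m-m\Phi_\chi(y)$. By (\ref{eq:beta}), the surjection $\Weyl\otimes\Weyl\to B$, $a\otimes b\mapsto a\beta b$, is equivariant. So the action integrates to $G\times G$, and every subbimodule of $B$ is stable. The projection to the invariants sends $a\beta b$ to $a^\natural b^\natural\beta$, where $a\mapsto a^\natural$ is the Reynolds operator of $\Weyl$. Hence $B^{G\times G}=\A(\chi)$, and $(\Weyl J\beta\Weyl)^{G\times G}=J$ for every two-sided ideal $J\subset\A(\chi)$.

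Choose a bimodule complement to $\Weyl J\beta\Weyl$ in $B$. Its invariants form a two-sided ideal complementary to $J$. So the regular $\A(\chi)$-bimodule is semisimple, which is equivalent to the claim.
\end{proof}

\subsection{Extension to the boundary}\label{SS_extension}
Let $\M:=j_{!*}\K\subset j_*\K$ be the minimal extension of $\K$ to $\overline G$. By Lemma \ref{Lem:K}, it is simple and holonomic.

\begin{Prop}\label{Prop:extension}
Suppose that $\Delta(\xi)+\chi(\xi)\notin\Z_{\leqslant0}$ for all $\xi\in\Xi$. Then the section $dg\otimes\kappa$ of $\omega_{\overline G}\otimes j_*\K$ lies in $\omega_{\overline G}\otimes\M$.
\end{Prop}
\begin{proof}
We work in a chart (\ref{eq:chart}), and write $g=utu'$ with $t=t(z)$. By (\ref{eq:Haar}), we must show that $\prod_kz_k^{-p_\g(\xi_k)-1}\kappa$ is a section of $\M$.

No weight of $V$ changes sign on our cone. So we can choose the Darboux basis in (\ref{eq:comoment}) with $w_i(\xi_k)\geqslant0$ for all $i,k$. Then the functions $t^{w_i}=\prod_kz_k^{w_i(\xi_k)}$ are regular on the whole chart, and $\sum_iw_i(\xi_k)=p_V(\xi_k)$. Set $c_k:=\frac12p_V(\xi_k)+\chi(\xi_k)$ and $\partial_k:=\partial/\partial z_k$.

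At the point $g$, the field $z_k\partial_k$ equals $(\Ad_u\xi_k)^R$. By (\ref{eq:LR}) and (\ref{eq:comoment}),
$$z_k\partial_k\kappa=u(\Phi_\chi(\xi_k))\kappa=c_k\kappa+\sum_iw_i(\xi_k)\,u(x_i)u(y_i)\kappa.$$
By (\ref{eq:K}), $\kappa\cdot u'^{-1}(y_i)=(ut)(y_i)\kappa=t^{-w_i}u(y_i)\kappa$. Therefore
\begin{equation}\label{eq:Euler}
z_k\partial_k\kappa=c_k\kappa+\sum_iw_i(\xi_k)\,t^{w_i}\,u(x_i)\cdot\kappa\cdot u'^{-1}(y_i).
\end{equation}
Note that $w_i(\xi_k)t^{w_i}=z_k\partial_k(t^{w_i})$. Consider the operator
$$\delta_k:=\partial_k-\sum_i\partial_k(t^{w_i})\;u(x_i)\otimes u'^{-1}(y_i).$$
It is a section of $D_{\overline G}\otimes\Weyl^e$ over the whole chart, boundary included. By (\ref{eq:Euler}), for every $b\in\Z^r$ we have
\begin{equation}\label{eq:lowering}
\delta_k(z^b\kappa)=(b_k+c_k)\,z_k^{-1}z^b\kappa.
\end{equation}

Since $\M$ is quasi-coherent and restricts to $\K$ on $G$, it contains $z^b\kappa$ when all $b_k$ are large. For an integer $b_k\geqslant-p_\g(\xi_k)$, the number $b_k+c_k$ lies in $\Delta(\xi_k)+\chi(\xi_k)+\Z_{\geqslant0}$, so it is nonzero. By (\ref{eq:lowering}) we can therefore lower each exponent $b_k$ to $-p_\g(\xi_k)-1$ without leaving $\M$.
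\end{proof}

\subsection{Proof of Theorem \ref{Thm:reduction}}
\begin{proof}
We prove (1), first for connected $G$. By Proposition \ref{Prop:extension}, the class $\beta$ lies in the image of the restriction map $\mathsf H(\overline G,\M)\to\mathsf H(G,\K)$. The source is a semisimple $\Weyl$-bimodule by Theorem \ref{Thm:Mochizuki}. So $B$ is semisimple, and Lemma \ref{Lem:invariants} applies.

In general, let $\A^\circ$ be the reduction for $G^\circ$, and set $\Gamma:=G/G^\circ$. By the connected case, the smash product $\A^\circ\#\Gamma$ is a semisimple $\A^\circ$-bimodule. Averaging projectors over $\Gamma\times\Gamma$ shows that it is semisimple as a bimodule over itself. So it is a finite product of simple algebras. The same is then true of $\A(\chi)=(\A^\circ)^\Gamma\cong e(\A^\circ\#\Gamma)e$, where $e\in\C\Gamma$ is the averaging idempotent.

Now we prove (2). Since $\Delta(-\xi)=\Delta(\xi)$, the hypothesis implies that $(G,V)$ is positive. By Proposition \ref{Prop:geometry} and Corollary \ref{Cor:gr}, $\gr\A(\chi)=\C[Y]$ is a nonzero domain. So $\A(\chi)$ is a nonzero domain, and the product in (1) has exactly one factor.
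\end{proof}

\begin{Rem}
Let $G=\C^\times$ act on $\C^m$, $m\geqslant2$, by scalars, and let $V=T^*\C^m$. The condition in (1) is $m/2\pm\chi\notin\Z_{\leqslant0}$. It fails exactly when the algebra $\A(\chi)$ of twisted differential operators on $\mathbb P^{m-1}$ has a nonzero finite dimensional module. In particular, the strict inequality in (2) cannot be replaced by a weak one.
\end{Rem}

\section{Simplicity of $\D_\lambda$}
The algebras $\A(\chi)$ usually form a proper subfamily of the algebras $\A_\lambda$. For finite or semisimple $G$ there is only one of them. We now show that one simple quantization is enough.

\subsection{Passing to a generic parameter}
Let $Y$ be any conical symplectic singularity, and let $\lambda_0,\lambda\in\h$. Let $\B$ be the pull-back of $\A_\h$ under $t\mapsto\lambda_0+t(\lambda-\lambda_0)$. This is a filtered algebra, free over $\C[t]$. Its associated graded $P$ is a finitely generated Poisson $\C[t]$-algebra with $\deg t>0$ and $P/tP=\C[Y]$. The next lemma plays the role of \cite[Proposition 2.10]{L1}.

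\begin{Lem}\label{Lem:center}
For every two-sided ideal $J\subset\B$, the center of $\B/J$ is a finitely generated $\C[t]$-module.
\end{Lem}
\begin{proof}
Consider modules $M=I'/I$, where $I\subset I'$ are homogeneous Poisson ideals of $P$, and set $Z(M):=\{m\in M\mid\{P,m\}=0\}$. The associated graded of the center of $\B/J$ embeds into $Z(P/\gr J)$. So it suffices to show that every $Z(M)$ is finitely generated over $\C[t]$. Note that $Z$ is left exact.

Suppose first that $tM=0$ and $M\neq0$. Associated primes of $M$ are homogeneous Poisson ideals. If $\mathfrak p\subset\C[Y]$ is a maximal one, then the elements killed by $\mathfrak p$ form a nonzero Poisson submodule that is torsion free over $\C[Y]/\mathfrak p$. By Noetherian induction, we may assume that $M$ itself is of this kind. Since $Y$ has finitely many symplectic leaves, \cite{Ka}, the ideal $\mathfrak p$ defines the closure of a leaf. So the fraction field $F$ of $\C[Y]/\mathfrak p$ has Poisson center $\C$. Take a shortest $F$-linear relation among given elements of $Z(M)$, with one coefficient equal to $1$. Bracketing with $\C[Y]$ shows that all its coefficients lie in $\C$. Hence $\dim_\C Z(M)\leqslant\dim_F(F\otimes M)<\infty$.

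In general, the $t$-torsion of $M$ has a finite filtration with quotients killed by $t$. So we may assume that $M$ has no $t$-torsion. Then $Z(M)/tZ(M)$ embeds into $Z(M/tM)$, and the graded Nakayama lemma finishes the proof.
\end{proof}

\begin{Prop}\label{Prop:generic}
If $\A_{\lambda_0}$ is simple for one $\lambda_0\in\h$, then $\A_\lambda$ is simple for Weil generic $\lambda$.
\end{Prop}
\begin{proof}
{\it Step 1}. We show that $\B\otimes_{\C[t]}\C(t)$ is simple, for any $\lambda$. Let $J$ be the intersection of $\B$ with a nonzero ideal of this algebra. Then $J\neq0$ and $Q:=\B/J$ is torsion free over $\C[t]$. It follows that $J\not\subset t\B$. Since $\B/t\B=\A_{\lambda_0}$ is simple, we get $tQ=Q$. So $t$ is invertible in $Q$, and hence in the center of $Q$. By Lemma \ref{Lem:center}, this center is a free $\C[t]$-module of finite rank. So it is zero, and $Q=0$.

{\it Step 2}. Choose coordinates on $\h$ and a $\C[\h]$-basis of $\A_\h$ containing $1$. The structure constants are polynomials with coefficients in a countable subfield $k\subset\C$. They define an algebra $\A_{\mathbb K}$ over the field of rational functions $\mathbb K:=k(\h)$.

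Suppose that the coordinates of $\lambda$ are algebraically independent over $k$, which is a Weil generic condition. Then so are those of $\lambda_0+t(\lambda-\lambda_0)$, as one sees by setting $t=1$. Hence both $\B\otimes_{\C[t]}\C(t)$ and $\A_\lambda$ are obtained from $\A_{\mathbb K}$ by extending the base field. By Step 1, $\A_{\mathbb K}$ is simple. The center of $\A_\lambda$ is $\C$, because the Poisson center of $\C[Y]$ is $\C$. So $\A_{\mathbb K}$ is central simple over $\mathbb K$, and therefore $\A_\lambda$ is simple.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
\begin{proof}
By Proposition \ref{Prop:geometry}, $Y$ is a conical symplectic singularity of the stated dimension. By Theorem \ref{Thm:reduction}(2), $\A(0)$ is a simple filtered quantization of $\C[Y]$. By Proposition \ref{Prop:Losev}(1), it is isomorphic to some $\A_{\lambda_0}$. Now apply Proposition \ref{Prop:generic} and then Proposition \ref{Prop:Losev}(2).
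\end{proof}

\section{Applications}
\subsection{Examples of positive pairs}\label{SS_examples}
Positivity depends only on $G^\circ$, and is preserved by products of pairs. When $G^\circ$ is a torus, it means that the action has finite kernel. Here are two non-abelian families.

\begin{Cor}\label{Cor:quiver}
Let $\mathfrak M(\alpha)$ be the reduced affine quiver variety, at moment map value $0$, for an arbitrary quiver and dimension vector $\alpha$. All quantizations of its $\Q$-factorial terminalizations are simple.
\end{Cor}
\begin{proof}
Let $(\cdot,\cdot)$ be the symmetrized Euler form. Let $\Sigma_0$ be the set of $\sigma>0$ such that $(\gamma,\sigma-\gamma)\leqslant-2$ whenever $0<\gamma<\sigma$, see \cite[Corollary 5.7]{CB1}. By \cite[Theorem 1.1]{CB2}, direct sum of representations identifies $\mathfrak M(\alpha)$ with a product of symmetric powers of varieties $\mathfrak M(\sigma)$, $\sigma\in\Sigma_0$. This identification is graded and Poisson, see \cite{BS}. We have $S^mY(G,V)=Y(G^m\rtimes S_m,V^{\oplus m})$. So it suffices to check positivity for $G=\operatorname{GL}_\sigma/\C^\times$ acting on the space $V$ of $\sigma$-dimensional representations of the doubled quiver, where $\sigma\in\Sigma_0$.

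Let $\xi\in\mathfrak{gl}_\sigma$ be real, diagonal and not scalar. For $c\in\R$, let $\gamma=\gamma(c)$ be the dimension vector of the sum of its eigenspaces with eigenvalues $>c$, and set $\gamma':=\sigma-\gamma$. Then
$$p_V(\xi)=\int_\R\sum_{i\to j}(\gamma_i\gamma_j'+\gamma_i'\gamma_j)\,dc,\qquad p_\g(\xi)=\int_\R\sum_i\gamma_i\gamma_i'\,dc.$$
Hence $\Delta(\xi)=-\frac12\int_\R(\gamma,\gamma')\,dc>0$.
\end{proof}

\begin{Lem}\label{Lem:almost_all}
Let $G$ be connected and semisimple. Among the $G$-modules $E$ in which no simple factor fixes a nonzero vector, all but finitely many (up to isomorphism) satisfy $p_E>2p_\g$ on $\tf_\R\setminus\{0\}$.
\end{Lem}
\begin{proof}
The function $p_E$ is a seminorm invariant under the Weyl group $W$. So for every root $\alpha$ and every $w\in W$,
$$2p_E(\xi)\geqslant p_E(w\xi-s_\alpha w\xi)=|\alpha(w\xi)|\,p_E(\alpha^\vee).$$
Fix a $W$-invariant norm on $\tf_\R$. Let $\Pi$ be the set of simple roots of a simple factor in which $\xi$ has the largest component. For $\alpha\in\Pi$ we have $\max_w|\alpha(w\xi)|\geqslant\epsilon|\xi|$, where $\epsilon>0$ depends only on $G$.

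The invariants of the $\mathfrak{sl}_2$-subalgebra attached to $\alpha$ have codimension at most $2p_E(\alpha^\vee)$ in $E$. The intersection of these subspaces over $\alpha\in\Pi$ is zero. So $p_E(\alpha^\vee)\geqslant\dim E/(2\dim T)$ for some $\alpha\in\Pi$. Thus $p_E(\xi)\geqslant\epsilon|\xi|\dim E/(4\dim T)$, and the inequality can fail only when $\dim E$ is bounded.
\end{proof}

\subsection{Differential operators on rings of invariants}
\begin{proof}[Proof of Theorem \ref{Thm:LS}]
Take $V=U\oplus U^*$, so that $\Weyl=D(U)$. By (\ref{eq:comoment}), an element $x\in\g$ acts on $\C[U]$ as the operator $\Phi_\chi(x)$, where $\chi=\frac12\operatorname{tr}_U$. On $\tf_\R$ we have
$$\Delta+\chi=\tfrac12(p_U+p_{U^*})-p_\g+\tfrac12(p_U-p_{U^*})=p_U-p_\g.$$
So $\A(\chi)$ is simple by Theorem \ref{Thm:reduction}(2).

Restriction of operators to $\C[U]^G$ gives a unital homomorphism $\A(\chi)\to D(U\quo G)$ whose image contains $\C[U]^G$. Let $J$ be a nonzero two-sided ideal of $D(U\quo G)$. Taking iterated commutators with functions, we find a nonzero function in $J$. So the preimage of $J$ in $\A(\chi)$ is nonzero, and hence $1\in J$. The last sentence of the theorem is clear for $\g^{\oplus m}$ and otherwise follows from Lemma \ref{Lem:almost_all}.
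\end{proof}

\subsection{Equivalences and the generalized Bernstein inequality}
Several statements are deduced in \cite{L1} from the simplicity of $\D_\lambda$. They now hold for all positive pairs.

\begin{Cor}
Let $(G,V)$ be positive, $Y=Y(G,V)$ and $\lambda\in\h$.
\begin{enumerate}
\item If $\lambda'-\lambda$ lies in the image of $\operatorname{Pic}(X^{reg})$, then the categories of coherent modules over $\D_\lambda$ and $\D_{\lambda'}$ are equivalent.
\item Every Harish-Chandra $\A_\lambda$-bimodule has finite length. Every finitely generated $\A_\lambda$-module $M$ satisfies $2\operatorname{GKdim}M\geqslant\operatorname{GKdim}(\A_\lambda/\operatorname{Ann}M)$.
\item The wall-crossing functors for $Y$ are perverse derived equivalences, in the precise sense of \cite[Proposition 6.3]{L1}.
\end{enumerate}
\end{Cor}
\begin{proof}
The proof of (1) at the end of \cite[Section 5.3]{L1} uses the hypothesis on $Y$ only through the simplicity of the sheaves $\D_\lambda$. Part (2) is proved in \cite[Section 6.1]{L1} assuming simplicity of the quantizations of $X\times X$. This assumption holds because $(G\times G,V\oplus V)$ is positive. Part (3) requires in addition that the formal slices to the leaves of $Y$ be conical. By Step 1 of the proof of Proposition \ref{Prop:geometry}, these slices are completions of the cones $Y(L,V'/V'^L)$.
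\end{proof}

For quantizations that are themselves quantum Hamiltonian reductions, compare (2) with \cite{L4}.

\end{document}
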